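\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem*{theo*}{Theorem}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theo]{Remark}
\newtheorem{example}[theo]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\q}{\mathfrak q}
\newcommand{\m}{\mathfrak m}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\sign}{sign}

\begin{document}

\title{Topological $I$-equivalence of links beyond Milnor invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Two links are $I$-equivalent if they cobound disjoint topologically embedded cylinders, possibly wild.
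Milnor invariants survive this relation, and we show that they are far from classifying it.
We prove a local Chen--Milnor theorem near a wild cylinder, and a vanishing theorem for the twisted intersection forms of the complement.
These imply that Blanchfield forms and $p$-group signature defects are preserved up to peripheral error terms.
As applications, we obtain infinitely many $I$-equivalence classes of boundary links in each odd dimension, and we show that a knot of odd dimension at least $3$ and its parallel copy bound disjoint topological disks if and only if the knot is slice.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

In 1965, Stallings \cite{Stallings} considered link concordance with no regularity assumption at all.
Two links in $S^{n+2}$ are \emph{$I$-equivalent} if they cobound disjoint cylinders $S^n\times[0,1]$ in $S^{n+2}\times[0,1]$ which are merely topologically embedded.
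This relation contains both concordance and Milnor's non-ambient isotopy \cite{Milnor}, and it is very flexible.
Coning makes every knot $I$-equivalent to the unknot.
Wild cylinders do more: by Giffen's shift-spinning construction, a component of a classical link can be replaced by any of its satellites of winding number one (see \cite{Hillman,Melikhov}).
In particular, neither signatures nor the Alexander polynomial modulo norms are preserved.

What is known to survive is of a nilpotent nature.
The nilpotent quotients of the link group are invariants \cite{Stallings}.
So are Milnor invariants \cite{Casson,Giffen}, and refinements such as Cochran's derived invariants \cite{Cochran,Melikhov}.
None of these sees the difference between a boundary link and a trivial link, and none gives any information on links of $n$-spheres when $n\geq2$.

This raises the converse question: is the nilpotent information all that $I$-equivalence retains?
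In its simplest form, it asks whether every boundary link bounds disjoint topological disks in the ball.
For piecewise-linear disks, Rolfsen \cite{Rolfsen} reduced the classical case to concordance modulo local knots, and the answer is negative.
For arbitrary disks the question has, to our knowledge, remained open in all odd dimensions.
The difficulty is that a wild disk has no tubular neighborhood and no compact exterior, whereas the usual concordance obstructions rely on finiteness and duality for that exterior.

Our approach has a parallel in the work of Audoux, Meilhan and Yasuhara on surface-links \cite{AMY}.
Their Chen--Milnor theorem shows that the nilpotent quotients of the group of a smooth surface-link see the surface only through its meridians and its loop-longitudes.
We prove a local analogue of this principle for wild cylinders (Theorem \ref{th:local}): close enough to a component, a representation to a finite $p$-group takes values in the subgroup generated by the meridian and the longitude.
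Away from the cylinders, the twisted homology may be very large, but we show that its intersection form is identically zero, because it vanishes modulo every power of the augmentation ideal (Theorem \ref{th:vanish}).
Wildness can therefore alter a concordance obstruction only by terms defined over the peripheral subgroups, and such terms can be eliminated.

This settles the question in the negative (Theorems \ref{th:real} and \ref{th:parallel}).

\begin{theo*}
Let $L$ be a link in $S^3$ with at least two components, other than a $2$-component link of linking number $\pm1$.
Then infinitely many pairwise non $I$-equivalent links have the same nilpotent peripheral system as $L$, hence the same Milnor invariants.

Moreover, for every odd $n\geq1$, the $2$-component boundary links in $S^{n+2}$ form infinitely many $I$-equivalence classes.
\end{theo*}

The obstructions are explicit, and they give precise answers for familiar links.
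\begin{itemize}
\item The Witt class of the multivariable Blanchfield form at any non-peripheral prime is an invariant of $I$-equivalence (Theorem \ref{th:Bl}).
This yields a Fox--Milnor condition for wild disks.
\item If an odd-dimensional knot and its parallel copy bound disjoint topological disks, then the knot is algebraically slice (Section \ref{sec:parallel}).
For odd $n\geq3$, taking parallel copies embeds the whole knot concordance group in the set of $I$-equivalence classes.
\item If an iterated Bing double of a knot $J$ bounds disjoint topological disks, then the Levine--Tristram signature of $J$ vanishes at all roots of unity of prime power order (Section \ref{sec:Bing}).
Here abelian coefficients give nothing, and nilpotent groups of large class are used.
\end{itemize}
We do not classify links up to $I$-equivalence.
Our method also says nothing about even $n$, or about the case excluded in the theorem (Remark \ref{rem:Hopf}).

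\medskip

Section \ref{sec:ext} sets up compact approximations to the complement of an $I$-equivalence.
The two key theorems are stated in Section \ref{sec:group}.
We derive the invariants in Section \ref{sec:inv}, where earlier work is also discussed, and we apply them in Section \ref{sec:appli}.
The proofs of the two key theorems occupy Section \ref{sec:proofs}.

\subsection*{Definitions and Conventions}

Throughout, $n\geq1$ is odd and $n+3=2k$.
A \emph{link} is a smooth, ordered, oriented submanifold $L=L_1\sqcup\cdots\sqcup L_m$ of $S^{n+2}$ whose components are $n$-spheres.
Its exterior $E_L$ has boundary components $T_i\cong S^n\times S^1$.
We write $\mu_i$ for a meridian of $L_i$.
If $n=1$, then $\lambda_i$ is its preferred longitude; if $n>1$, then $\lambda_i$ is the trivial loop.
Primes are used for the same objects attached to a second link $L'$.

Set $Z:=S^{n+2}\times[0,1]$.
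An \emph{$I$-equivalence} from $L$ to $L'$ is the image $A=A_1\sqcup\cdots\sqcup A_m$ of a continuous injection of $m$ copies of $S^n\times[0,1]$ into $Z$, such that $A_i$ meets $\partial Z$ exactly along its two ends, and these are $L_i\times\{0\}$ and $L_i'\times\{1\}$, with the orientations required of a concordance.
After adding collars, we always assume that $A$ is a product near $\partial Z$.
We set $X:=Z\setminus A$.

We also adopt the following conventions:
\begin{itemize}
\item homology has integer coefficients unless others are displayed;
\item the group $H:=H_1(E_L)$ is written multiplicatively, with basis $t_i:=[\mu_i]$;
\item the lower central series of a group is $G_1:=G$, $G_{c+1}:=[G,G_c]$;
\item the \emph{nilpotent peripheral system} of a link consists of the nilpotent quotients of its group, together with the images of the meridians and longitudes.
\end{itemize}

\section{$I$-equivalences and their exteriors}\label{sec:ext}

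We begin with examples showing which kind of invariant can be hoped for.
We then collect the little that Alexander duality says about an arbitrary $I$-equivalence.

\subsection{An intuitive approach}

Tying a local knot $J$ in $L_i$ is an $I$-equivalence, and it multiplies the Alexander polynomial by $\Delta_J(t_i)$.
Giffen's satellite move multiplies it by a polynomial in $t_i$ and $[\lambda_i]$.
In both cases, the new factor involves only the classes carried by the boundary torus of one component.

\begin{example}\label{ex:run}
Let $L$ consist of a trefoil and a $0$-framed parallel copy.
Parallel Seifert surfaces show that $L$ is a boundary link.
The torsion of its Alexander module has order $u^2-u+1$, where $u=t_1t_2$.
This factor is not carried by either boundary torus, so the two moves above cannot remove it.
We will see in Example \ref{ex:run2} that no $I$-equivalence can.
\end{example}

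\begin{remark}\label{rem:disks}
A link bounds disjoint, properly embedded topological disks in $B^{n+3}$ if and only if it is $I$-equivalent to the trivial link.
One direction is clear.
For the other, add a collar, so that each disk is smooth near its boundary.
Pick a small ball around a smooth point of each disk.
The disks have codimension two and so do not separate; hence these balls can be tubed together in their complement.
Removing the resulting ball leaves an $I$-equivalence to the trivial link.
\end{remark}

\subsection{Homology of the complement}

The first lemma goes back to \cite{Stallings}.

\begin{lemma}\label{lem:global}
The inclusions of $E_L$ and $E_{L'}$ in $X$ are homology isomorphisms.
\end{lemma}

\begin{proof}
Cap off $Z$ by closed balls $B_0$ and $B_1$ to form $S^{n+3}$.
The set $A\cup B_1$ is homeomorphic to a contractible finite complex, so its complement is acyclic by Alexander duality.
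The space $B_0\setminus L$ is contractible.
Using the collars and excision, we get
\[
H_*(X,E_L)\cong H_*\big(S^{n+3}\setminus(A\cup B_1),\,B_0\setminus L\big)=0.
\]
The same argument applies to $L'$.
\end{proof}

By a \emph{neighborhood} of $A_i$ we mean a connected open neighborhood in $Z$ which misses the other components.
Meridians and longitudes are taken close enough to the links to lie in it.

\begin{lemma}\label{lem:local}
Let $U$ be a neighborhood of $A_i$.
\begin{enumerate}
\item The space $U\setminus A_i$ is connected, and the kernel of $H_1(U\setminus A_i)\to H_1(U)$ is generated by $\mu_i$.
\item We have $\mu_i=\mu_i'$ and $\lambda_i=\lambda_i'$ in $H_1(U\setminus A_i)$.
\item There is a neighborhood $V\subset U$ of $A_i$ such that the image of $H_1(V\setminus A_i)$ in $H_1(U\setminus A_i)$ is generated by $\mu_i$ and $\lambda_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Excision and Lemma \ref{lem:global}, applied to $A_i$ alone, give
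\[
H_*(U,U\setminus A_i)\cong H_*(Z,Z\setminus A_i)\cong H_*(S^{n+2},S^{n+2}\setminus L_i).
\]
This vanishes in degrees $0$ and $1$.
In degree $2$ it is infinite cyclic, generated by a meridian disk of $L_i$.
The exact sequence of the pair gives (1).

A meridian disk of $L_i'$ is also a generator.
It is the same one, since both disks have the same intersection number with $A_i$.
Hence $\mu_i=\mu_i'$.
The longitudes are homotopic in $U$, along $A_i$, so by (1) they differ by a multiple of $\mu_i$.
This multiple is zero, because both longitudes vanish in $H_1(Z\setminus A_i)=\Z\mu_i$.
This proves (2).

Since $A_i$ is a compact absolute neighborhood retract, it has a neighborhood $V\subset U$ whose inclusion in $U$ is homotopic to a map into $A_i$.
Every class of $H_1(V\setminus A_i)$ then becomes a multiple of $\lambda_i$ in $H_1(U)$, and (3) follows from (1).
\end{proof}

In particular $H_1(X)$ and $H_1(E_{L'})$ are both identified with $H$, and $[\mu_i']=t_i$.

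\subsection{Compact exteriors}

Choose smooth functions $h_i\colon Z\to[0,\infty)$ with zero set exactly $A_i$.
By a partition of unity, we can arrange that $h_i$ does not depend on the $[0,1]$ coordinate near $\partial Z$, and equals there the squared distance to $L_i$, or to $L_i'$, close to that component.

\begin{defi}\label{def:ext}
Let $\delta>0$ be a small common regular value of the $h_i$.
The associated \emph{compact exterior} of $A$ and its \emph{walls} are
\[
X_\delta:=\{z\in Z\mid h_i(z)\geq\delta\text{ for all }i\}
\quad\text{and}\quad
Y_i:=h_i^{-1}(\delta).
\]
\end{defi}

After rounding corners, $X_\delta$ is a compact smooth oriented $2k$-manifold.
Its boundary is the union of $E_L$, of $E_{L'}$ and of the walls, glued along $\partial Y_i=T_i\sqcup T_i'$.
The $X_\delta$ exhaust $X$, and $Y_i$ lies in any prescribed neighborhood of $A_i$ once $\delta$ is small.

We stress that $X_\delta$ and $Y_i$ need not be connected, and that their Betti numbers are not under control.

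\section{Group and peripheral system of an $I$-equivalence}\label{sec:group}

We now describe what nilpotent coefficients see of the walls and of the exterior.

\subsection{A local Chen--Milnor theorem}

Stallings' theorem \cite{Stallings} states that a map between connected complexes which is bijective on $H_1$ and surjective on $H_2$ induces isomorphisms on all nilpotent quotients of the fundamental groups.
No finiteness is required.
By Lemma \ref{lem:global}, every homomorphism from $\pi_1(E_L)$ to a nilpotent group thus extends uniquely to $\pi_1(X)$.

\begin{defi}
A \emph{coefficient system} is a homomorphism $\phi\colon\pi_1(X)\to G$, where either $G$ is a finite $p$-group for some prime $p$, or $G=H$ and $\phi$ is the abelianization.
Its $i$-th \emph{peripheral subgroup} is the abelian subgroup
\[
P_i:=\langle\phi(\mu_i),\phi(\lambda_i)\rangle\subset G,
\]
which is well defined up to conjugation.
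\end{defi}

For $G=H$ and $n=1$, the group $P_i$ is generated by $t_i$ and $\prod_{j\neq i}t_j^{\operatorname{lk}(L_i,L_j)}$.
For $G=H$ and $n>1$, it is generated by $t_i$.

The following result is proved in Section \ref{sec:prooflocal}.

\begin{theo}\label{th:local}
Let $\phi$ be a coefficient system.
Each $A_i$ has a neighborhood $V_i$ such that $\phi$ maps $\pi_1(V_i\setminus A_i)$ onto a conjugate of $P_i$.
In particular, for $\delta$ small enough, $\phi$ maps the fundamental group of each component of $Y_i$ into a conjugate of $P_i$.
\end{theo}

Since $P_i$ is abelian, Lemma \ref{lem:local}\,(2) has the following consequence, which contains the known invariance of Milnor invariants.

\begin{cor}\label{cor:periph}
The pairs $(\phi(\mu_i),\phi(\lambda_i))$ and $(\phi(\mu_i'),\phi(\lambda_i'))$ are conjugate in $G$.
\end{cor}

\subsection{Intersection forms}

A coefficient system defines an equivariant intersection form on $H_k(X_\delta;\Z[G])$, with values in $\Z[G]$.
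Our second key result is proved in Section \ref{sec:proofvanish}.

\begin{theo}\label{th:vanish}
For every coefficient system and every $\delta$, the intersection form on $H_k(X_\delta;\Z[G])$ is zero.
\end{theo}

\begin{remark}\label{rem:flat}
The form is then also zero with coefficients in any localization of $\Q[H]$ or $\C[H]$, by flatness.
When $G$ is finite, it is zero with coefficients in any unitary representation of $G$, since $\C[G]$ is semisimple.
\end{remark}

\section{Invariants of $I$-equivalence}\label{sec:inv}

By Theorem \ref{th:vanish}, the usual concordance obstructions vanish on $\partial X_\delta$.
By Theorem \ref{th:local}, the walls contribute only peripheral terms to them.
We exploit this first for $G=H$, and then for finite $p$-groups.

\subsection{Blanchfield forms}

Let $\K$ be $\Q$ or $\C$.
We equip $\Lambda:=\K[H]$ with the involution which conjugates scalars and inverts the elements of $H$.
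In this subsection, $P_i$ is the peripheral subgroup of $H$.

\begin{defi}
A prime ideal $\q$ of $\Lambda$ is \emph{admissible} if it is generated by an irreducible element, is preserved by the involution, and contains none of the $t_i-1$.
It is \emph{non-peripheral} if, in addition, $\q\cap\K[P_i]=0$ for all $i$.
\end{defi}

Fix an admissible prime $\q$.
The localization $R:=\Lambda_\q$ is a discrete valuation ring.
The manifolds $T_i$ and $T_i'$ are $R$-acyclic, because $t_i-1$ is a unit.
We use the following standard facts on linking forms (see \cite{Hillman}); the prefix $T$ denotes the torsion submodule.
\begin{itemize}
\item Let $N$ be a compact oriented $(2k-1)$-manifold, with a homomorphism from its fundamental group to $H$, whose boundary is $R$-acyclic.
Then $TH_{k-1}(N;R)$ carries a nonsingular linking form $\Bl_\q(N)$.
Reversing the orientation changes its sign.
Cutting $N$ along an $R$-acyclic hypersurface splits it as an orthogonal sum.
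\item A form is \emph{metabolic} if some submodule equals its own orthogonal.
The underlying module then has even length.
\item Every Witt class contains a unique \emph{anisotropic} form, that is, a form which vanishes on no nonzero submodule.
Its module is annihilated by the maximal ideal.
\end{itemize}

\begin{prop}\label{prop:metab}
With suitable orientations on the walls, the form
\[
\Bl_\q(E_L)\oplus-\Bl_\q(E_{L'})\oplus\bigoplus_i\Bl_\q(Y_i)
\]
is metabolic.
\end{prop}

\begin{proof}
Set $W:=X_\delta$, and take all coefficients in $R$.
Up to sign, the displayed form is $\Bl_\q(\partial W)$.

The intersection form of $W$ is zero by Remark \ref{rem:flat}.
By duality and universal coefficients, this says that the image of $H_k(W)\to H_k(W,\partial W)$ is torsion.
Hence a class of $H_k(W,\partial W)$ whose boundary is torsion is itself torsion.
It follows that the sequence
\[
TH_k(W,\partial W)\xrightarrow{\ \partial\ }TH_{k-1}(\partial W)\xrightarrow{\ j\ }TH_{k-1}(W)
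\]
is exact.
Duality pairs its two outer terms nonsingularly, and makes $\partial$ and $j$ adjoint up to sign.
Therefore $(\operatorname{Im}\partial)^\perp=\ker j=\operatorname{Im}\partial$.
\end{proof}

Suppose that $\K=\C$ and that $u\in H$ is primitive.
For each $\xi\in S^1\setminus\{1\}$, the ideal $(u-\xi)$ is an admissible prime.
We denote by $e_\xi(N)$ the length of $TH_{k-1}(N;R)$ at this prime.

\begin{theo}\label{th:Bl}
Let $L$ and $L'$ be $I$-equivalent links.
\begin{enumerate}
\item If $\q$ is non-peripheral, then $\Bl_\q(E_L)$ and $\Bl_\q(E_{L'})$ are Witt equivalent.
\item Let $u\in H$ be primitive and let $\zeta\in S^1$.
Suppose that for each $i$ there is a character $\chi_i\colon H/P_i\to S^1$ with $\chi_i(u)=\zeta$.
Then, for all $\xi\in S^1\setminus\{1,\zeta^{-1}\}$,
\[
e_\xi(E_L)+e_{\zeta\xi}(E_L)\equiv e_\xi(E_{L'})+e_{\zeta\xi}(E_{L'})\pmod 2.
\]
\end{enumerate}
\end{theo}

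\begin{proof}
Choose $\delta$ as in Theorem \ref{th:local}, for $G=H$.
The cellular chain complex of $Y_i$ over $\Lambda$ is then obtained from a free complex over $\K[P_i]$ by extending scalars.

In case (1), the ring $R$ contains the field of fractions of $\K[P_i]$.
So $H_*(Y_i;R)$ is free and $\Bl_\q(Y_i)=0$.
Proposition \ref{prop:metab} gives the result.

In case (2), consider the automorphism of $\Lambda$ which sends each $h\in H$ to $\chi_i(h)h$.
It fixes $\C[P_i]$ pointwise, and it sends the ideal $(u-\zeta\xi)$ to $(u-\xi)$.
It therefore identifies the localizations of the chain complex of $Y_i$ at these two primes, so that $e_\xi(Y_i)=e_{\zeta\xi}(Y_i)$.
By Proposition \ref{prop:metab},
\[
e_\xi(E_L)+e_\xi(E_{L'})+\sum_ie_\xi(Y_i)\equiv0\pmod2,
\]
and the same holds with $\zeta\xi$ in place of $\xi$.
Adding the two congruences cancels the walls.
\end{proof}

\begin{example}\label{ex:run2}
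The trivial link has no torsion in $H_{k-1}(E_L;\Lambda)$.
So if a link bounds disjoint topological disks, then each non-peripheral prime divides the order of its torsion module to an even power.
For the link of Example \ref{ex:run}, the prime $(u^2-u+1)$ of $\Q[H]$ is non-peripheral and occurs once (see Section \ref{sec:parallel}).
Hence this boundary link does not bound disjoint topological disks.
\end{example}

\subsection{Signature defects}

In this subsection $n=1$, and $M_L$ is the $0$-surgery on $L$.

For a closed oriented $3$-manifold $M$ with a unitary representation $\gamma$ of dimension $d$, we denote by $\rho(M,\gamma)$ the invariant of Atiyah, Patodi and Singer \cite{APS}.
It depends only on the isomorphism class of the flat bundle, is additive under disjoint union, and changes sign with the orientation.
If $\gamma$ extends over a compact smooth oriented $4$-manifold $W$ bounded by $M$, then
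\begin{equation}\label{eq:APS}
\rho(M,\gamma)=d\cdot\sign(W)-\sign_\gamma(W),
\end{equation}
where $\sign_\gamma$ is the signature of the twisted intersection form.

\begin{theo}\label{th:rho}
Let $L$ and $L'$ be $I$-equivalent links in $S^3$.
Let $\phi\colon\pi_1(E_L)\to G$ be a homomorphism to a finite $p$-group which kills all longitudes.
Then there is a homomorphism $\phi'\colon\pi_1(E_{L'})\to G$ which kills all longitudes, with $\phi'(\mu_i')$ conjugate to $\phi(\mu_i)$ for all $i$, and with the following property.

Let $\alpha$ and $\beta$ be unitary representations of $G$.
Suppose that, for each $i$, the matrices $\alpha\phi(\mu_i)$ and $\beta\phi(\mu_i)$ are similar and do not have $1$ as an eigenvalue.
Then
\[
\rho(M_L,\alpha\phi)-\rho(M_L,\beta\phi)=\rho(M_{L'},\alpha\phi')-\rho(M_{L'},\beta\phi').
\]
\end{theo}

\begin{proof}
Extend $\phi$ to $\pi_1(X)$, and let $\phi'$ be its restriction to $\pi_1(E_{L'})$.
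Corollary \ref{cor:periph} gives the assertions on longitudes and meridians.
Choose $\delta$ as in Theorem \ref{th:local}.

For each of the tori $T_i$ and $T_i'$, glue a copy of $S^1\times D^2\times[0,1]$ to $X_\delta$ along a bicollar of this torus in $\partial X_\delta$, so that the longitude bounds a disk.
We obtain a $4$-manifold $W$ over which $\phi$ extends.
Up to a global change of orientation,
\[
\partial W=M_L\sqcup-M_{L'}\sqcup\bigsqcup_i\widehat Y_i,
\]
where $\widehat Y_i$ is the wall $Y_i$ with its two boundary tori filled in.

The tori and the solid tori are acyclic for $\alpha$ and for $\beta$, by the assumption on eigenvalues.
So the twisted homology of $W$ is that of $X_\delta$.
By Remark \ref{rem:flat}, both twisted signatures of $W$ vanish.
Since $\alpha$ and $\beta$ have the same dimension, \eqref{eq:APS} gives $\rho(\partial W,\alpha\phi)=\rho(\partial W,\beta\phi)$.

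On each component of $\widehat Y_i$, the homomorphism $\phi$ takes values in a conjugate of the cyclic group $P_i=\langle\phi(\mu_i)\rangle$.
The restrictions of $\alpha$ and $\beta$ to this group are isomorphic.
Hence $\rho(\widehat Y_i,\alpha\phi)=\rho(\widehat Y_i,\beta\phi)$, and the formula follows.
\end{proof}

\subsection{Relation to previous works}

\subsubsection{Chen--Milnor theorems}
The presentation in \cite{AMY} is obtained from a cut-diagram, which records the double curves of a projection.
A wild surface has no such diagram, and we do not use that presentation itself.
The point of contact with \cite{AMY} is its description of the peripheral data of a surface, namely a meridian together with a longitude for each loop.
Theorem \ref{th:local} says that this description remains valid near a wild cylinder.
The nilpotence argument in its proof is in the spirit of the treatment of wild links and wild concordances by Milnor \cite{Milnor} and Giffen \cite{Giffen}.

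\subsubsection{Locally flat and piecewise-linear cylinders}
For locally flat concordance, the Fox--Milnor condition for links and the invariance of Blanchfield forms up to Witt equivalence are classical \cite{Kawauchi,Hillman}.
The invariance of $\rho$ for $p$-group representations is due to Levine \cite{LevineEta}.
Signature obstructions to slicing Bing doubles were obtained in \cite{Cimasoni,Harvey,Cha}, and algebraic sliceness in \cite{CLR}.

Discarding the contribution of local knots is the usual way to pass to piecewise-linear cylinders \cite{Rolfsen}; see \cite{FNOP} for a recent instance.
The new point here is that the cylinders are arbitrary.
The filtration used to prove Theorem \ref{th:vanish} is also familiar from the compact case, where it shows that a twisted homology group is torsion.
That conclusion needs finite generation, whereas the vanishing of the form does not.

\subsubsection{Singular disks}
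Bartels proved that every link of dimension $n\geq2$ bounds singular disks with disjoint images \cite{Bartels}.
Theorem \ref{th:parallel} shows that, for odd $n$, such disks cannot in general be made injective, even by wild maps.

\section{Examples and applications}\label{sec:appli}

Two of our three applications use the following satellite construction, for $n=1$.
Let $\eta$ be a curve in $E_L$ which is unknotted in $S^3$.
Every homotopy class of loops in $E_L$ contains such a curve, by crossing changes.
Given a knot $J$, replace a tubular neighborhood of $\eta$ by $E_J$, matching the meridian of $J$ with the longitude of $\eta$ and conversely.
The ambient manifold is again $S^3$, and $L$ becomes a link $L(\eta,J)$.

The degree one map from $E_J$ to the solid torus induces a homology equivalence
\begin{equation}\label{eq:f}
f_J\colon E_{L(\eta,J)}\longrightarrow E_L
\end{equation}
which is the identity on the boundary.
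By Stallings' theorem, $L(\eta,J)$ and $L$ have the same nilpotent peripheral system.

\subsection{Realization result}

\begin{theo}\label{th:real}
Let $L$ be a link in $S^3$ with $m\geq2$ components.
If $m=2$, assume that its linking number is not $\pm1$.
Then there are a curve $\eta$ and infinitely many knots $J$ such that the links $L(\eta,J)$ are pairwise not $I$-equivalent.
\end{theo}

\begin{proof}
We first find $u$ and $\zeta\neq1$ satisfying the hypothesis of Theorem \ref{th:Bl}\,(2).
If $m\geq3$, each $P_i$ has rank less than $m$.
So some primitive $u\in H$ has infinite order in every $H/P_i$, and we take $\zeta=-1$.
If $m=2$ and the linking number is $\ell$, then $u=t_1t_2$ generates both groups $H/P_i\cong\Z/\ell\Z$.
We take for $\zeta$ a primitive $|\ell|$-th root of unity, or $-1$ if $\ell=0$.

Let $\eta$ be an unknotted curve in the class $u$, and localize at $(u-\xi)$ for some $\xi\in S^1\setminus\{1\}$.
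A tubular neighborhood of $\eta$ and its boundary are $R$-acyclic, since $u-1$ is a unit.
The Mayer--Vietoris sequence gives
\[
H_1(E_{L(\eta,J)};R)\cong H_1(E_L;R)\oplus H_1(E_J;R).
\]
Hence
\[
e_\xi(E_{L(\eta,J)})=e_\xi(E_L)+\operatorname{ord}_\xi\Delta_J.
\]

For $r\geq1$, let $J_r$ be a twist knot with Alexander polynomial $rt^2-(2r-1)t+r$.
Its roots $\xi_r^{\pm1}$ are simple, lie on $S^1$, and have real part $1-\frac1{2r}$.
They are distinct for distinct $r$, and they tend to $1$.
As $\zeta\neq1$, there is an $r_0$ such that $\zeta\xi_r\notin\{1,\xi_s,\xi_s^{-1}\}$ for all $r,s\geq r_0$.

For such $r$ and $s$, the quantity $e_{\xi_r}+e_{\zeta\xi_r}$ for $L(\eta,J_s)$ exceeds that for $L$ by $1$ if $s=r$, and by $0$ otherwise.
By Theorem \ref{th:Bl}\,(2), the links $L(\eta,J_s)$ with $s\geq r_0$ are pairwise not $I$-equivalent.
\end{proof}

\begin{remark}\label{rem:Hopf}
For a knot, and for a $2$-component link of linking number $\pm1$, every peripheral subgroup is the whole coefficient group.
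The walls can then absorb all our obstructions.
This is not just a defect of the method: every knot is $I$-equivalent to the unknot, and Giffen's move shows that a $2$-component link of linking number $\pm1$ with an unknotted component is $I$-equivalent to a Hopf link.
We do not know whether this remains true when both components are knotted.
\end{remark}

\subsection{Parallel copies}\label{sec:parallel}

We return to an arbitrary odd $n$.
For a knot $J\subset S^{n+2}$, let $J^{(2)}$ consist of $J$ and a parallel copy with the same orientation, taken along a Seifert hypersurface.
This is a boundary link.

We recall three classical results \cite{LevineCob,LevineInv,Kearton}; see also \cite{Hillman}.
Two knots are algebraically concordant if and only if their Blanchfield forms over $\Q[u^{\pm1}]$ are Witt equivalent.
For $n\geq3$, algebraically concordant knots are concordant.
For each odd $n$, there are infinitely many algebraic concordance classes of knots.

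\begin{theo}\label{th:parallel}
If $J^{(2)}$ and $J'^{(2)}$ are $I$-equivalent, then $J$ and $J'$ are algebraically concordant.
For odd $n\geq3$, these two links are $I$-equivalent if and only if $J$ and $J'$ are concordant.
\end{theo}

\begin{proof}
Take $\K=\Q$ and $u=t_1t_2$.
Here $P_i=\langle t_i\rangle$.
The Blanchfield form of a knot splits into primary parts.
The prime $u-1$ does not occur, and the primes that are not preserved by the involution contribute a metabolic form.
So it suffices to compare the $g$-primary parts, for each symmetric irreducible $g\in\Q[u^{\pm1}]$ prime to $u-1$.

The ideal $\q=(g(t_1t_2))$ is a non-peripheral prime of $\Lambda=\Q[u^{\pm1},t_1^{\pm1}]$.
The exterior of $J^{(2)}$ is the union of $E_J$ and $S^n\times\Pi$, where $\Pi$ is a pair of pants, and the meridian of $J$ represents $u$.
Their common boundary is $R$-acyclic.
The homology of $S^n\times\Pi$ is free over $R$, since $H_0(\Pi;R)=0$ and $\Pi$ is homotopy equivalent to a graph.
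Hence $\Bl_\q(E_{J^{(2)}})$ is obtained from the $g$-primary Blanchfield form of $J$ by extending scalars to $R$.

Let $b$ be the anisotropic form in the Witt class of the difference of the $g$-primary forms of $J$ and $J'$.
It is defined on a vector space $V$ over the field $\kappa=\Q[u^{\pm1}]/(g)$.
Its extension $b_R$ is defined on $V\otimes_\kappa\kappa(t_1)$, and is Witt trivial by Theorem \ref{th:Bl}\,(1).

We claim that $b_R$ is still anisotropic.
Otherwise, there is a vector $v\neq0$ with $b_R(v,v)=0$.
After rescaling, $v$ is a polynomial in $t_1$ with $v(1)\neq0$.
Evaluation at $t_1=1$ commutes with the involution, so $b(v(1),v(1))=0$, which is a contradiction.
An anisotropic, Witt trivial form is zero.
Hence $V=0$, and the first assertion follows.

For $n\geq3$, algebraic concordance implies concordance.
Conversely, a concordance from $J$ to $J'$ has trivial normal bundle, and a push-off gives a concordance from $J^{(2)}$ to $J'^{(2)}$.
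\end{proof}

Taking for $J'$ the unknot and using Remark \ref{rem:disks}, we obtain the following.

\begin{cor}
For odd $n\geq3$, a knot in $S^{n+2}$ and its parallel copy bound disjoint topological disks in $B^{n+3}$ if and only if the knot is slice.
\end{cor}

\subsection{Bing doubles}\label{sec:Bing}

Let $O$ be the trivial $m$-component link in $S^3$.
Its group $F$ is free on meridians $x_1,\ldots,x_m$.
The Bing double of $J$ is $O(\eta,J)$, where $O\cup\eta$ is the Borromean link and $\eta$ represents $[x_1,x_2]$.
Iterated Bing doubles arise in the same way from iterated commutators.

For such curves $\eta$, the link $O(\eta,J)$ has the Alexander module of $O$, so Theorem \ref{th:Bl} does not help.
We denote by $\sigma_J$ the Levine--Tristram signature function of $J$.

\begin{theo}\label{th:Bing}
Let $\eta$ be an unknotted curve representing a nontrivial element $w\in[F,F]$.
If $O(\eta,J)$ and $O(\eta,J')$ are $I$-equivalent, then $\sigma_J(\xi)=\sigma_{J'}(\xi)$ for every root of unity $\xi$ of prime power order.
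In particular, if $O(\eta,J)$ bounds disjoint topological disks, then $\sigma_J$ vanishes at all these points.
\end{theo}

\begin{proof}
Let $\xi$ have order a power of $p$, and let $c\geq2$ be such that $w\in F_c\setminus F_{c+1}$.

We first build the representations.
The group $F/F_{c+1}$ is finitely generated, torsion-free and nilpotent, hence residually a finite $p$-group \cite{Gruenberg}.
It thus has a finite $p$-group quotient $Q$ in which the central element $w$ has order at least that of $\xi$.
Induce to $Q$ the character $w\mapsto\xi$ of $\langle w\rangle$.
Then multiply by the character of $F$ which sends every $x_i$ to a root of unity whose order is a power of $p$ larger than $|Q|$.
We obtain a unitary representation $\alpha$ of $F$, of some dimension $d$, such that $\alpha(w)=\xi\cdot\mathrm{Id}$ and no $\alpha(x_i)$ has $1$ as an eigenvalue.

Define $\beta$ by taking for $\beta(x_i)$ a diagonal matrix similar to $\alpha(x_i)$.
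This representation is abelian, so $\beta(w)=\mathrm{Id}$.
The image $G$ of $\alpha\oplus\beta$ is a finite $p$-group with $G_{c+1}=1$.
We denote by $\psi\colon F\to G$ the quotient map, and we regard $\alpha$ and $\beta$ as representations of $G$.

Apply Theorem \ref{th:rho} to $\phi=\psi\circ(f_J)_*$, with $f_J$ as in \eqref{eq:f}.
Since $f_{J'}$ induces isomorphisms on nilpotent quotients, the resulting map $\phi'$ equals $\psi'\circ(f_{J'})_*$ for some $\psi'\colon F\to G$.
Moreover, $\psi'(x_i)$ is conjugate to $\psi(x_i)$.
As $w\in F_c$ and $G_{c+1}=1$, the image of $w$ depends only on the images of the $x_i$ modulo $[G,G]$.
Hence $\psi'(w)=\psi(w)$.

It remains to compute the $\rho$-invariants, which is standard (compare \cite{COT,Cha}).
Let $\gamma$ be a unitary representation of $F$.
Glue $M_O\times[0,1]$ to $M_J\times[0,1]$, identifying a neighborhood of $\eta$ with the surgery solid torus of $M_J$.
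This gives a cobordism from $M_O\sqcup M_J$ to $M_{O(\eta,J)}$.
The representation extends over it, sending the meridian of $J$ to $\gamma(w)$.
The twisted first homology of the solid torus injects in that of $M_J$.
By Mayer--Vietoris, the second homology of the cobordism, twisted or not, therefore comes from its boundary, and both signatures in \eqref{eq:APS} vanish.

Now $\rho(M_O,\gamma)=0$, because $M_O$ bounds a boundary sum of copies of $S^1\times B^3$.
If $\gamma(w)=\omega\cdot\mathrm{Id}$ with $\omega$ of prime power order or equal to $1$, the contribution of $M_J$ is $\dim\gamma\cdot\sigma_J(\omega)$, up to a universal sign \cite{CG}.
Hence the two sides of the formula in Theorem \ref{th:rho} are $d\,\sigma_J(\xi)$ and $d\,\sigma_{J'}(\xi)$, up to this same sign.

For the last assertion, take for $J'$ the unknot and use Remark \ref{rem:disks}.
\end{proof}

\section{Local Chen--Milnor theorem and vanishing of intersection forms}\label{sec:proofs}

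We finally prove the two results of Section \ref{sec:group}.
Only Lemmas \ref{lem:global} and \ref{lem:local} are used.

\subsection{Peripheral subgroups: proof of Theorem \ref{th:local}}\label{sec:prooflocal}

For $G=H$, the statement follows from Lemma \ref{lem:local}\,(3), applied to any neighborhood $U$ of $A_i$.
Suppose now that $G$ is a finite $p$-group.

Fix a path in $S^{n+2}\times\{0\}$ from the basepoint to a point of $L_i$, which meets $L$ only at its endpoint and is radial near it.
Every neighborhood $U$ of $A_i$ contains a final segment of this path.
Using the path to base loops, we obtain a well-defined subgroup
\[
G(U):=\phi\big(\pi_1(U\setminus A_i)\big)\subset G,
\]
which contains $P_i$.
If $V\subset U$, then $G(V)\subset G(U)$.

Choose $U$ so that $G(U)$ has the least possible order, and let $V\subset U$ be given by Lemma \ref{lem:local}\,(3).
Then $G(V)=G(U)$, so the composite
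\[
H_1(V\setminus A_i)\longrightarrow H_1(U\setminus A_i)\longrightarrow G(U)/[G(U),G(U)]
\]
is surjective.
The image of the first map is generated by $\mu_i$ and $\lambda_i$.
Hence $P_i$ surjects onto the abelianization of $G(U)$.
A subgroup of a nilpotent group which surjects onto the abelianization is the whole group.
Therefore $G(U)=P_i$, and we may take $V_i=U$.

For $\delta$ small, the wall $Y_i$ lies in the connected space $V_i\setminus A_i$.
This gives the last assertion.
\qed

\subsection{Intersection forms: proof of Theorem \ref{th:vanish}}\label{sec:proofvanish}

Set $S:=\Z[G]$.
If $G=H$, fix any prime $p$.
Let $\m$ be the kernel of the augmentation $S\to\Z/p\Z$.
It is a two-sided ideal, preserved by the involution.

\begin{lemma}\label{lem:krull}
We have $\bigcap_r\m^r=0$, and $H_*(X,E_L;S/\m^r)=0$ for all $r\geq1$.
\end{lemma}

\begin{proof}
If $G=H$, then $S$ is a Noetherian domain, and the first assertion is Krull's intersection theorem.
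If $G$ is a finite $p$-group, the augmentation ideal of $(\Z/p\Z)[G]$ is nilpotent.
So some power of $\m$ lies in $pS$, and $\bigcap_rp^rS=0$.

The group $G$ acts trivially on each quotient $\m^j/\m^{j+1}$.
By Lemma \ref{lem:global} and universal coefficients, $H_*(X,E_L;\m^j/\m^{j+1})=0$.
The second assertion follows by induction on $r$, from the long exact coefficient sequences.
\end{proof}

Let $a,b\in H_k(X_\delta;S)$, and fix $r\geq1$.
The image of $a\cdot b$ in $S/\m^r$ is the intersection number of the reductions $a_r$ and $b_r$ of these classes modulo $\m^r$.

By Lemma \ref{lem:krull}, the class $a_r$ is homologous in $X$ to a cycle in $E_L$.
This homology has compact support, so it takes place in some compact exterior $X_{\delta'}\supset X_\delta$.
In $X_{\delta'}$, the class $a_r$ therefore comes from the boundary, and it has zero intersection with every class.
Intersection numbers are preserved by the inclusion $X_\delta\subset X_{\delta'}$, so $a_r\cdot b_r=0$.

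We have shown that $a\cdot b\in\m^r$ for every $r$.
By Lemma \ref{lem:krull}, $a\cdot b=0$.
\qed

\begin{thebibliography}{99}

\bibitem{APS} M.~F. Atiyah, V.~K. Patodi and I.~M. Singer, \emph{Spectral asymmetry and Riemannian geometry II}, Math. Proc. Cambridge Philos. Soc. 78 (1975).

\bibitem{AMY} B.~Audoux, J.-B. Meilhan and A.~Yasuhara, \emph{Milnor-type invariants for surface-links and cut-diagrams}, arXiv:2109.14578.

\bibitem{Bartels} A.~Bartels, \emph{Higher dimensional links are singular slice}, Math. Ann. 320 (2001).

\bibitem{Casson} A.~J. Casson, \emph{Link cobordism and Milnor's invariant}, Bull. London Math. Soc. 7 (1975).

\bibitem{CG} A.~J. Casson and C.~McA. Gordon, \emph{On slice knots in dimension three}, Proc. Sympos. Pure Math. 32, Part 2, Amer. Math. Soc., 1978.

\bibitem{Cha} J.~C. Cha, \emph{Link concordance, homology cobordism, and Hirzebruch-type defects from iterated $p$-covers}, J. Eur. Math. Soc. 12 (2010).

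\bibitem{CLR} J.~C. Cha, C.~Livingston and D.~Ruberman, \emph{Algebraic and Heegaard--Floer invariants of knots with slice Bing doubles}, Math. Proc. Cambridge Philos. Soc. 144 (2008).

\bibitem{Cimasoni} D.~Cimasoni, \emph{Slicing Bing doubles}, Algebr. Geom. Topol. 6 (2006).

\bibitem{Cochran} T.~D. Cochran, \emph{Geometric invariants of link cobordism}, Comment. Math. Helv. 60 (1985).

\bibitem{COT} T.~D. Cochran, K.~E. Orr and P.~Teichner, \emph{Structure in the classical knot concordance group}, Comment. Math. Helv. 79 (2004).

\bibitem{FNOP} S.~Friedl, M.~Nagel, P.~Orson and M.~Powell, \emph{Satellites and concordance of knots in $3$-manifolds}, Trans. Amer. Math. Soc. 371 (2019).

\bibitem{Giffen} C.~H. Giffen, \emph{Link concordance implies link homotopy}, Math. Scand. 45 (1979).

\bibitem{Gruenberg} K.~W. Gruenberg, \emph{Residual properties of infinite soluble groups}, Proc. London Math. Soc. 7 (1957).

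\bibitem{Harvey} S.~L. Harvey, \emph{Homology cobordism invariants and the Cochran--Orr--Teichner filtration of the link concordance group}, Geom. Topol. 12 (2008).

\bibitem{Hillman} J.~A. Hillman, \emph{Algebraic invariants of links}, second edition, World Scientific, 2012.

\bibitem{Kawauchi} A.~Kawauchi, \emph{On the Alexander polynomials of cobordant links}, Osaka J. Math. 15 (1978).

\bibitem{Kearton} C.~Kearton, \emph{Cobordism of knots and Blanchfield duality}, J. London Math. Soc. 10 (1975).

\bibitem{LevineCob} J.~Levine, \emph{Knot cobordism groups in codimension two}, Comment. Math. Helv. 44 (1969).

\bibitem{LevineInv} J.~Levine, \emph{Invariants of knot cobordism}, Invent. Math. 8 (1969).

\bibitem{LevineEta} J.~Levine, \emph{Link invariants via the eta invariant}, Comment. Math. Helv. 69 (1994).

\bibitem{Melikhov} S.~A. Melikhov, \emph{Topological isotopy and Cochran's derived invariants}, Contemp. Math. 772, Amer. Math. Soc., 2021.

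\bibitem{Milnor} J.~Milnor, \emph{Isotopy of links}, in Algebraic geometry and topology, Princeton Univ. Press, 1957.

\bibitem{Rolfsen} D.~Rolfsen, \emph{Piecewise-linear $I$-equivalence of links}, London Math. Soc. Lecture Note Ser. 95, Cambridge Univ. Press, 1985.

\bibitem{Stallings} J.~Stallings, \emph{Homology and central series of groups}, J. Algebra 2 (1965).

\end{thebibliography}

\end{document}
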